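\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{Strong irreducibility is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A Heegaard splitting of a closed orientable $3$-manifold into handlebodies $V$ and $W$ is strongly irreducible if every meridian disk of $V$ meets every meridian disk of $W$, that is, if its Hempel distance is at least two. We prove that there is an algorithm which decides this from a Heegaard diagram. No assumption is made on the manifold or on the genus.
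\end{abstract}

\maketitle

\section*{Introduction}

Let $P$ be a Heegaard surface of genus at least two, dividing a closed orientable $3$-manifold $M$ into handlebodies $V$ and $W$. Its \textit{distance}, introduced by J. Hempel \cite{He}, is the distance in the curve complex of $P$ between the curves that bound disks in $V$ and those that bound disks in $W$. Following A. Casson and C. Gordon \cite{CG}, $P$ is \textit{weakly reducible} if its distance is at most one, and \textit{strongly irreducible} otherwise. Much of the theory of Heegaard splittings begins with this dichotomy.

An upper bound for a distance of this kind can be verified by exhibiting a path. For knots in $1$-bridge position, S. Cho, D. McCullough and A. Seo \cite{CMS} showed that such a path amounts to a level position of the knot. Lower bounds are harder, since infinitely many pairs of disks must be excluded. H. Masur and S. Schleimer \cite{MS} compute the Hempel distance up to an error depending on the genus, which does not separate the small values. Strong irreducibility is decidable for non-Haken hyperbolic manifolds by work of T. Colding, D. Gabai and D. Ketover \cite{CGK}, and for small Seifert manifolds by the classification in \cite{MoS,Se}.

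Our main result, Theorem~\ref{thm:main}, says that strong irreducibility is decidable for every Heegaard splitting of every closed orientable $3$-manifold. We do not decide whether a weakly reducible splitting is reducible, and we obtain no useful bound on the running time.

The method of \cite{CGK} is to find an isotopy through surfaces of bounded area. It breaks down when $M$ contains incompressible tori, since a surface of fixed genus can spiral around them arbitrarily often. We therefore cut $M$ along a maximal system of tori. In Section~\ref{sec:moves} we show that a weak reduction becomes visible in the pieces after a sequence of moves of the tori. To find the possible moves, one must solve a homeomorphism problem for strongly irreducible surfaces with boundary in the pieces. This occupies Sections~\ref{sec:flat} to~\ref{sec:cap}, and uses min-max theory for metrics in which the tori collapse. In Section~\ref{sec:algorithm} we show that the moves reach only finitely many configurations up to homeomorphism.

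Several ideas are borrowed. Section~\ref{sec:closed} follows the scheme of \cite{CGK}, with labels as in \cite{RS} and loops of disks as in \cite{Ba}. Boundary compression of annuli, as in Section~\ref{sec:moves}, is used in \cite{Ko,He}, and the double saddle in Lemma~\ref{lem:flat} comes from \cite{CoS}. Proposition~\ref{prop:area} combines the monotonicity trick of M. Struwe \cite{St} with a differentiation argument from \cite{MNS}.

\section{Moving tori across boxes}
\label{sec:moves}

Until the final theorem, $3$-manifolds are compact, orientable and irreducible. We use geometrization and the standard algorithms of $3$-manifold theory, for which see \cite{La}. The surfaces called $P$ and $R$ divide the ambient manifold into two \textit{sides} $V$ and $W$, possibly disconnected, and homeomorphisms are required to respect the sides. A \textit{$V$-curve} is an essential simple closed curve in the surface that is null-homotopic in $V$, and a \textit{$W$-curve} is defined similarly. A surface having both is \textit{bicompressible}. It is then \textit{weakly reducible} if some $V$-curve is disjoint from some $W$-curve, and \textit{strongly irreducible} if not.

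In this section $M$ is closed, and $P$ is a closed connected bicompressible surface of genus at least two for which $\pi_1P\to\pi_1M$ is nontrivial. Let $\T$ be a union of disjoint incompressible tori. A \textit{position} is an isotopic copy of $\T$ that meets $P$ transversely, in curves essential in $\T$. It is \textit{reduced} if no annulus of $P-\T$ is parallel into $\T$ through a component of $M-(P\cup\T)$. Pushing across such components reduces any position. A position is \textit{weak} if $P-\T$ contains a $V$-curve and a $W$-curve that are disjoint.

\begin{definition}
A \textit{box} is a submanifold $B=Z\times[0,1]$, where $Z$ is an incompressible torus or an essential annulus in one, such that:
\begin{enumerate}
\item $P\cap B$ is connected, and its boundary consists of essential curves in $Z\times\{0,1\}$;
\item the only critical points of the height function on $P\cap B$ are two saddles at the same level;
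\item $P\cap B$ contains a $V$-curve and a $W$-curve.
\end{enumerate}
\end{definition}

Thus $\chi(P\cap B)=-2$. If $Z$ is a torus, the slopes at its two ends have intersection number at most $4$.

\begin{lemma}\label{lem:move}
Let $\T$ be a reduced position. Then $P-\T$ contains a $V$-curve and a $W$-curve. Suppose that $\T$ is not weak, and let $\gamma,\gamma'\subset P$ be equal or disjoint simple closed curves, such that $\gamma$ is homotopic in $V$ to a loop missing $\T$, and likewise $\gamma'$ in $W$. If both cross $P\cap\T$ essentially, then there is a box $Z\times[0,1]$ meeting $\T$ in $Z\times\{0\}$, such that pushing $\T$ across it lowers the intersection number with $\gamma\cup\gamma'$.
\end{lemma}

\begin{proof}
Put the curves in minimal position. Since $\T\cap V$ is incompressible in $V$, some arc $\alpha$ of $\gamma-\T$ is homotopic, in $V$ cut along $\T$, into an annulus $A$ of $\T\cap V$. We claim that $\alpha$ and an arc of $A$ bound a disk $\delta$ there, and that a boundary curve $c$ of a neighborhood of $\alpha\cup(P\cap\T)$ in $P$ is a $V$-curve.

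If $\alpha$ joins the two boundary curves of $A$, Dehn's lemma gives $\delta$. Compressing $A$ along $\delta$ gives a disk bounded by $c$, and $c$ is essential because $\T$ is reduced. Otherwise $\alpha\cup A$ has a pair of pants as a neighborhood, whose group has cyclic image. By the loop theorem, one of the two boundary curves running along $\alpha$ bounds a disk. This gives both $\delta$ and $c$, and $c$ is essential because $\alpha$ is.

In the same way $\gamma'$ gives $\alpha'$, $\delta'$ and a $W$-curve $c'$. Applying the construction to any $V$-curve or $W$-curve that crosses $\T$ proves the first assertion.

Since $\T$ is not weak, $c$ and $c'$ intersect essentially. So $\alpha$ and $\alpha'$ are distinct, and they end on the same side of a common curve of $P\cap\T$. Let $P_0$ be a neighborhood of their union with the curves on which they end. It is connected, contains $c\cup c'$, and has Euler characteristic $-2$. Push $\T$ across $\delta$ and $\delta'$. The new curves of intersection lie in $\partial P_0$.

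If a new curve bounded a disk in $P$, then $c\cup c'$ would lie in a once-punctured torus. Its boundary would be a $V$-curve missing $c'$, and $\T$ would be weak. If a new curve were inessential in the torus, an innermost one would therefore be a $V$-curve or a $W$-curve missing $c\cup c'$, and again $\T$ would be weak. So the new curves are essential. Let $\Gamma\subset\T$ be the union of the curves on which $\alpha,\alpha'$ end with the arcs $(\delta\cup\delta')\cap\T$, and let $Z$ be a neighborhood of $\Gamma$ together with its complementary disks. A neighborhood of $Z\cup\delta\cup\delta'$ is the required box.
\end{proof}

A \textit{move} consists of pushing $\T$ across such a box and then reducing. The reductions take place away from the box, which ends up disjoint from the new position.

\begin{corollary}\label{cor:moves}
If $P$ is weakly reducible, then a sequence of moves takes any reduced position to a weak one.
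\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:move} repeatedly to a disjoint $V$-curve $\gamma$ and $W$-curve $\gamma'$. If, say, $\gamma$ misses $\T$, then the position is weak, because $\gamma$ is disjoint from $\gamma'$, and from $c'$ when $\gamma'$ crosses $\T$.
\end{proof}

\section{Surfaces in flat blocks}
\label{sec:flat}

A \textit{block} is a $3$-manifold bounded by a nonempty union of incompressible tori, in which every incompressible torus is boundary parallel. A block is of one of three types. It may be hyperbolic. It may be \textit{triangular}, that is, Seifert fibered over a hyperbolic orbifold which is a sphere with a total of three holes and cone points. Or it may be \textit{flat}, that is, $T^2\times I$ or the twisted $I$-bundle over the Klein bottle.

In a manifold with boundary, our surfaces will have no closed components and no null-homotopic boundary curves. Two of them are \textit{twist equivalent} if they are isotopic relative to the boundary after Dehn twists along boundary parallel tori. When the boundary consists of tori, an incompressible surface is the union of an essential surface and boundary parallel annuli. We use the following standard facts.
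\begin{enumerate}
\item[(A)] In a hyperbolic block, the essential surfaces of bounded Euler characteristic can be listed up to isotopy \cite[Theorem 6.12]{La}.
\item[(B)] In a Seifert manifold with boundary, an essential surface is vertical or horizontal \cite{Ja}. The vertical surfaces with given boundary are finite in number up to homeomorphisms fixing the boundary. The horizontal ones with given boundary are finite in number up to twists in the fiber direction along vertical tori and Klein bottles. If the base is hyperbolic, a horizontal surface of bounded Euler characteristic has bounded degree. Its boundary slopes then have bounded intersection with the fiber, and all but one of them determine the last up to finitely many choices. All of this is effective.
\item[(C)] Suppose that a compression body, or a manifold obtained from a boundary irreducible one without ball components, has a single $1$-handle, with cocore $m$. Then the boundary of an essential disk is isotopic to $\partial m$ or bounds a once-punctured torus containing $\partial m$.
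\end{enumerate}
In particular, in a block or a solid torus one can list the incompressible surfaces with given boundary and Euler characteristic, up to twist equivalence.

\begin{lemma}\label{lem:flat}
A strongly irreducible surface $R$ in a flat block has $\chi(R)=-2$. In $T^2\times I$, those which have given boundary and meet every incompressible torus lie, up to twist equivalence, in a finite computable list.
\end{lemma}

\begin{proof}
The block is filled by parallel tori, and possibly one Klein bottle. Isotope $R$ so that a regular level contains a $V$-curve, do the same with a $W$-curve, and join the two surfaces by a generic isotopy $R_t$. The set of times at which a regular level contains a $V$-curve is open, and is disjoint from the corresponding set for $W$. Fix a time in neither set. By an innermost disk argument, every regular level curve that is inessential in its torus bounds a disk in $R_t$.

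Cut $R_t$ along regular levels separating the critical values. Discard the pieces lying in such disks, and cap off the others with these disks. No capped piece has positive Euler characteristic. A pair of pants around a single saddle has a boundary curve that is inessential in its torus, so it contributes zero. By genericity at most one piece contributes, either by two saddles at one level or by one tangency with the Klein bottle. Since $\chi(R)=\chi(\partial V)$ is even and negative, it equals $-2$, and the piece has two saddles and only essential boundary curves.

After removing trivial circles of intersection, this piece is $R\cap(Z\times[0,1])$, satisfying conditions (1) and (2) for a box, with $Z$ in a level torus. The rest of $R$ consists of incompressible annuli. In $T^2\times I$, the complement of $Z\times[0,1]$ is two collars or the product of a pair of pants and a circle. If $R$ meets every incompressible torus, the slopes on $Z\times\{0,1\}$ are those of $\partial R$. This leaves finitely many possibilities up to twisting.
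\end{proof}

\begin{lemma}\label{lem:small}
Let $H$ be a block or a solid torus. Let $R\subset H$ meet every boundary torus, and suppose that the groups of its sides contain no $\ZZ^2$. If $\chi(R)=-2$, one can decide whether $R$ is weakly reducible. If $R$ is strongly irreducible with $\chi(R)=-2$, or is a union of annuli, one can decide whether a homeomorphism fixing $\partial H$ takes $R$ to a given surface.
\end{lemma}

\begin{proof}
Let $R$ be bicompressible with $\chi(R)=-2$. Compressing it maximally into $V$ requires a single disk $m_V$, and similarly we have $m_W$. By (C), these disks are canonical, and $R$ is weakly reducible exactly when their boundaries are disjoint or lie in a common once-punctured torus.

Otherwise $\partial m_V\cup\partial m_W$ cuts $R$ into disks and annuli. A homeomorphism from $R$ to the other surface, fixing the boundary and matching the canonical curves, is determined up to isotopy by finitely many choices and a twisting integer for each annulus. The sides, cut along $m_V$ and $m_W$, are bounded by tori, so they are solid tori. The homeomorphism extends exactly when it takes their meridians to meridians. This is a system of linear equations in the twisting integers. The same argument, without the disks, applies to a union of annuli.
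\end{proof}

\section{Families of bounded area}
\label{sec:area}

In this section and the next, $M$ is either a closed hyperbolic manifold or the union of a nonflat block $H$ and a hyperbolic block $Q$ along their entire boundaries. We define metrics $h_\eps$ on $M$ for small $\eps>0$. In the first case all of them are the hyperbolic metric.

In the second case, give $Q$ and $H$ complete geometric structures of finite volume. If $H$ is triangular, use an $\mathbb H^2\times\mathbb R$ structure with compact horizontal leaves and fibers of length at most $1$. Let $H_0$ be a compact core cut off by cusp tori whose horizontal circles have length at most $1/2$. In the base orbifold, a complete geodesic without transverse self-crossings runs straight out a cusp in both directions. By compactness, we can find $s,\theta>0$ such that every geodesic segment of length $2s$ centered in the image of $H_0$ either crosses itself at an angle of at least $\theta$, or crosses the image of $\partial H_0$ at an angle of at least $6/5$, at distance at least $2$ from its ends. We leave the metric unchanged within distance $s+2$ of $H_0$.

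Join corresponding cusps by regions with metric
\[
dr^2+u(r)^2dx^2+\rho_\eps(r)^2dy^2,\qquad \rho_\eps=\rho+\eps\kappa .
\]
Here $x,y$ are linear coordinates on the torus, $r$ increases toward $Q$, and $\kappa$ is a cutoff function equal to $1$ near $[0,3]$. We call $\{0\le r\le3\}$ the \textit{waist}. For some $c>0$ we require the following.
\begin{enumerate}
\item $\rho\ge0$ vanishes exactly on $[0,3]$, and $\rho''\ge c\rho$ and $|\rho'|\ge c\rho$.
\item $u>0$ is convex, and $u''\ge cu$ and $u'\ge cu$ for $r\ge2$.
\item If $H$ is hyperbolic, then $u(r)=u(3-r)$ and $u''\ge cu$ throughout. If $H$ is triangular, then $x$ is the fiber coordinate and $u$ is constant for $r\le1$.
\end{enumerate}
At the ends, $u$ and $\rho$ agree with the cusp metrics. The tori can be matched because the conformal type of a hyperbolic cusp can be changed while keeping the curvature negative \cite[Proposition 2.3]{Le}.

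A plane with unit normal $(n_r,n_x,n_y)$ has sectional curvature
\[
K=-n_y^2\,\frac{u''}{u}-n_x^2\,\frac{\rho_\eps''}{\rho_\eps}-n_r^2\,\frac{u'\rho_\eps'}{u\rho_\eps}\le0 .
\]
The area of a fixed surface $S$ is nondecreasing in $\eps$, and
\[
\eps\,\partial_\eps\area(S)=\int_S\omega,\qquad\text{where }\omega=\frac{\eps\kappa}{\rho_\eps}(1-n_y^2).
\]
A Dehn twist supported in a waist can be chosen to preserve $dr\wedge dx$. It then changes the area of $S$ by an amount that tends to $0$ with $\eps$.

\begin{lemma}\label{lem:minimal}
A closed connected embedded minimal surface $S$ in $(M,h_\eps)$ has $\chi(S)\le0$. Its area is at most a computable function of $m=1-\chi(S)+\int_S\omega$, independent of $\eps$.
\end{lemma}

\begin{proof}
Here \textit{bounded} means bounded by such a function, and $C$ denotes a bounded quantity. Let $A$ be the second fundamental form. The Gauss--Bonnet formula gives $\int_S(\frac12|A|^2-K)=-2\pi\chi(S)$. On the side $r\ge2$, and everywhere unless $H$ is triangular, $\omega-K$ has a positive lower bound, as one sees by treating $\rho\ge\eps$ and $\rho\le\eps$ separately. So the area there is bounded, and we may assume that $H$ is triangular.

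For a compactly supported function $\psi(r)$, the first variation along $\psi\,\partial_r$ is
\begin{equation}\label{eq:variation}
\int_S\Bigl(\psi'(1-n_r^2)+\psi\frac{u'}{u}(1-n_x^2)+\psi\frac{\rho_\eps'}{\rho_\eps}(1-n_y^2)\Bigr)=0 .
\end{equation}
Take $\psi=r$ on $[0,2]$, cut off in $[2,3]$. This bounds the integral of $1-n_r^2$ over $\{0\le r\le2\}$. There $n_r^2\le\omega$, so the area in the waist is bounded.

Let $\partial H_0$ be $\{r=r_0\}$, and put $a=\area(S\cap H_0)$. Take $\psi$ increasing linearly from $-2$ to $-1$ on $[r_0,0]$, cut off in $H_0$ and in the waist. On $[r_0,0]$ all terms of (\ref{eq:variation}) are nonnegative, and their sum with $\omega$ has a positive lower bound. Therefore
\begin{equation}\label{eq:total}
\area(S)\le C(1+a).
\end{equation}

The region $r_0\le r\le1$ is a circle of totally geodesic annuli $\{x=\text{const}\}$, which cut $S$ in embedded curves. Let $\nu$ be the average over $x$ of the number of arcs that meet $\{r=r_0\}$ at an angle of at least $1$. The contribution of arcs reaching $r=1$ is bounded, by the area bound in the waist. Any other arc cuts off a nonpositively curved disk whose remaining side has total curvature at most $1/2$. So the arc has total absolute curvature at least $1/2$. By the coarea formula, the average total curvature of the slices is at most $C\int_S|A|$. Hence
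\begin{equation}\label{eq:nu}
\nu\le C\bigl(1+\sqrt{\area(S)}\bigr).
\end{equation}

Call a point of $S\cap H_0$ \textit{regular} if $\int(|A|^2-K)<\eta$ on its intrinsic ball of radius $s+1$. On this ball $-K=n_x^2$. For small enough $\eta$, the curvature estimate of \cite{ChS} shows that the ball of radius $s$ is $C^1$-close to a vertical plane over a geodesic segment. As $S$ is embedded, the segment cannot cross itself at an angle $\theta$ or more. So the ball crosses $\partial H_0$ and contributes a definite amount to $\nu$.

An intrinsic ball of radius $t$ has area at most $(\pi+\pi|\chi(S)|)t^2$. A $3(s+1)$-separated subset of $S\cap H_0$ has at most $C\nu$ regular points and at most $C$ others. Thus $a\le C(1+\nu)$, which together with (\ref{eq:total}) and (\ref{eq:nu}) bounds the area.
\end{proof}

Let $\Sigma_z$, for $z\in D^k$ with $k\le2$, be a smooth family of closed embedded orientable surfaces whose components have total genus at most $g$. A \textit{deformation} is a family $f_z(\Sigma_z)$, where $f_z\in\operatorname{Diff}_0(M)$ depends smoothly on $z$ and is the identity for $z\in\partial D^k$. The \textit{width} is the infimum over deformations of the maximal area. We use the following theorem, from \cite{MSY} for $k=0$, and from Simon--Smith theory \cite{DP,Ke}, \cite[Theorem 2.1]{CGK} for $k>0$. If the width is positive and exceeds the areas on $\partial D^k$, then it equals $\sum n_i\area(S_i)$ for closed connected embedded minimal surfaces $S_i$ and positive integers $n_i$ with
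\[
\sum_{S_i\text{ orientable}}n_i\,g(S_i)+\frac12\sum_{S_i\text{ nonorientable}}n_i\,(g(S_i)-1)\le g .
\]
In the second sum, $g(S_i)$ counts crosscaps.

\begin{proposition}\label{prop:area}
There is a computable number $L_0=L_0(M,g)$ with the following property. Suppose that $L\ge L_0$ and that the surfaces $\Sigma_z$, $z\in\partial D^k$, have $h_{\eps_0}$-area less than $L$. Then for some $\eps\le\eps_0$, the family has a deformation all of whose members have $h_\eps$-area less than $L$.
\end{proposition}

\begin{proof}
The width $w(\eps)$ is nondecreasing and locally Lipschitz. Suppose that it is always at least $L$. It has a limit as $\eps\to0$, so it varies by less than $1$ on some interval $[\eps_1,2\eps_1]$.

Perturb this path of metrics slightly, so that it is transverse to the projection from B. White's manifold of minimal surfaces \cite{Wh}, as in \cite[Lemma 2]{MNS}. For almost every $\eps$, each minimal surface then lies on one of countably many smooth branches. So the perturbed width agrees almost everywhere with one of countably many functions $\sum n_i\area(S_i(\eps))$ satisfying the genus bound. At almost every point of agreement the derivatives agree. We therefore find $\eps$ and surfaces $S_i$ realizing the width with $\sum n_i\int_{S_i}\omega\le3$.

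All areas involved are at most $w(\eps_0)+1$, and $\eps_1$ was fixed before perturbing. So a small enough perturbation introduces only arbitrarily small errors in the proof of Lemma~\ref{lem:minimal}. In particular $\chi(S_i)\le0$, and the genus bound controls $\sum n_i(1-\chi(S_i))$. The lemma now bounds the width in terms of $M$ and $g$. Any sufficiently larger $L_0$ gives a contradiction.
\end{proof}

We have no control over $\eps$. What matters is that away from the waists, $h_\eps$ is bounded below by a fixed metric.

\section{Closed surfaces}
\label{sec:closed}

Call two closed surfaces in $M$ \textit{twist equivalent} if they are isotopic after Dehn twists in the waists.

\begin{proposition}\label{prop:closed}
Let $P\subset M$ be a closed connected bicompressible surface. Suppose that $\pi_1P\to\pi_1M$ is nontrivial and that the groups of the sides contain no $\ZZ^2$. Then one can decide whether $P$ is weakly reducible. If it is not, one can decide whether it is twist equivalent to a given surface $P'$ of the same kind.
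\end{proposition}

\begin{proof}
We first construct a finite graph. Triangulate the complement of a neighborhood of the waists, and enlarge the associated handles slightly so that they overlap. Let $S_1,\dots,S_p$ be their frontiers, together with a level torus on each side of each waist, close to the boundary of the triangulated part. Give each $S_i$ a thin product neighborhood, whose levels we call \textit{leaves}. A \textit{grid} $X$ is obtained by choosing between one and five leaves for each $i$, and deleting whatever lies between the two chosen tori nearest to each waist. There are finitely many combinatorial types of grids. Their faces are disks, and their complementary \textit{chambers} are balls and copies of $T^2\times I$, which we call \textit{necks}.

Let $F$ be twist equivalent to $P$ and transverse to $X$. Label the pair $(X,F)$ by $V$ if $F-X$ contains a $V$-curve, and similarly by $W$. The pair is \textit{weak} if two such curves are disjoint. It is \textit{tame} if it is not weak and has both labels or neither.

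Shrink the chambers slightly. Suppose that $F$ meets the boundary of a chamber in a curve that is inessential there but essential in $F$. An innermost such curve is a $V$-curve or a $W$-curve, and is disjoint from all other curves of $F-X$. So a tame pair has no such curves. When there are none, the balls contain no essential curves of $F$. Surger along all curves that are inessential in the boundaries of chambers, and discard the spheres. The result $F^X$ is isotopic to $F$. It meets $X$ in the components of $F\cap X$ that do not lie in disks of $F$, and it meets the balls in disks.

Labels can be computed by normal surface theory. By the last paragraph, a pair with both labels is weak unless all its $V$-curves and $W$-curves lie in a single neck, where Lemmas~\ref{lem:flat} and~\ref{lem:small} apply to $F^X$. So weakness and tameness are decidable. For a tame pair, the part of $F^X$ in a neck is, apart from disks, a union of annuli or a strongly irreducible surface. The same lemmas let us list without repetition the tame pairs $(X,F^X)$ with at most $n$ points on the edges of $X$, up to isotopy of pairs and twists in the necks. The list may also contain pairs that come from surfaces other than $P$.

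These pairs are the vertices of a graph $\mathcal G_n$. For a vertex $(X',F')$ and a grid $X\subset X'$, join $(X',F')$ to $(X,F'^X)$ if $(X,F')$ is tame, and \textit{mark} $(X',F')$ if $(X,F')$ is weak. Adjacent vertices give twist equivalent surfaces, and marked vertices give weakly reducible ones. Since passing from $F$ to $F^{X'}$ only replaces disks, it changes neither the labels, nor the weakness, nor the vertex determined by $(X,F)$.

Next we construct a square of surfaces. To \textit{pinch} a compressing disk is to isotope the surface near it into the compressed surface with a thin tube attached. We make the tube so thin that its meridian meets at most one tenth of the leaves of each $S_i$. Choose an explicit path $\lambda$ of surfaces, from $P$ with a disk in $V$ pinched to $P$ with a disk in $W$ pinched, and a similar path $\lambda'$ for $P'$. Let $L\ge L_0$ exceed their areas by $1$. Suppose that either
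\begin{enumerate}
\item[(i)] $P$ is weakly reducible, or
\item[(ii)] $P$ is isotopic to $\tau(P')$, where $\tau$ is a product of twists in the waists.
\end{enumerate}
We claim that for some $\eps$ there is a family $P_z$, $z\in[0,1]^2$, of area less than $L$, as follows. A disk in $V$ is pinched along the bottom side, and a disk in $W$ along the top. The left side is $\lambda$. The right side is $\tau(\lambda')$ in case (ii), and in case (i) it is a single surface with disjoint disks pinched in $V$ and $W$.

The disks on each side form a connected complex \cite{Mc}. Pinching the successive disks of a path, and releasing each after the next has been pinched, we obtain a null-homotopic loop of surfaces with all the required properties except the area bound. That bound holds on $\lambda$, and on $\tau(\lambda')$ for small $\eps$. At each point where two disks are pinched, apply Proposition~\ref{prop:area} with $k=0$ to the surface compressed along both. On each interval where one disk is pinched, apply it with $k=1$ to the surfaces compressed along that disk. In both steps we carry the tubes along and then make them thin. The loop now has area less than $L$. It is still null-homotopic, since $\operatorname{Diff}_0(M)$ is simply connected \cite{Ha,Ga}. Fill it, and apply Proposition~\ref{prop:area} with $k=2$. This proves the claim.

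We now choose grids. For $i=1,\dots,p$ in turn, we cover the square by closed polyhedra, at most five through any point, and assign distinct leaves of $S_i$ to them. For $z$ in a polyhedron, we ask that its leaf be in general position with $P_z$ and the earlier leaves at $z$. It must also meet $P_z$ in curves of bounded length, meet the curves of $P_z$ on the earlier leaves in a bounded number of points, and miss the pinched meridians along the top and bottom, and along the right side in case (i). By the coarea formula, such a leaf exists at each $z$, with bounds computable from $L$. The conditions are open, so they hold on the members of a cover of multiplicity three. Along $\lambda$ and $\tau(\lambda')$ we use instead covers of multiplicity two, and leaves, chosen explicitly in advance. This is possible because $\tau$ is supported away from all leaves. The leaves chosen at $z$ give a grid $X_z$, whose edges meet $P_z$ in at most $n$ points. Here $n$ is computable from $M$, $\lambda$ and $\lambda'$.

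Triangulate the square so that the polyhedra are subcomplexes. The grid and the labels are constant on open simplices. Give a simplex the value $-1$ if its only label is $V$, the value $1$ if its only label is $W$, and $0$ otherwise. Passing to a face enlarges the grid and can only remove labels, so simplices with values $-1$ and $1$ are never incident. The values are nonpositive along the bottom and nonnegative along the top. So a chain of incident simplices of value $0$ joins the left side to the right. Each of them is tame or weak. Consecutive tame ones give equal or adjacent vertices of $\mathcal G_n$. If a weak one follows a tame one, its grid is the smaller, and the vertex is marked.

The path $\lambda$ gives a known finite set of pairs. In case (i) the chain ends at a weak pair. Hence $P$ is weakly reducible if and only if a pair on $\lambda$ is weak or is connected in $\mathcal G_n$ to a marked vertex. If $P$ is strongly irreducible, no pair is weak. Then $P$ is twist equivalent to $P'$ if and only if a tame pair on $\lambda$ is connected to a tame pair on $\lambda'$.
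\end{proof}

\section{Capping off a block}
\label{sec:cap}

\begin{proposition}\label{prop:local}
Let $H$ be a block or a solid torus. Let $R\subset H$ be a bicompressible surface with no annulus components, which meets every boundary torus and whose sides are unions of handlebodies. If $H$ is a solid torus, assume that $\chi(R)=-2$. Then one can decide whether $R$ is weakly reducible. If it is not, then given another such surface $R'$ with the same boundary, one can either find a homeomorphism fixing $\partial H$ and taking $R'$ to $R$, or certify that they are not twist equivalent.
\end{proposition}

Section~\ref{sec:flat} covers flat blocks and solid tori. For any other block, let $G$ be a connected surface of genus two with $\partial G=\partial R$. Its union with the annuli $V\cap\partial H$ is a closed orientable surface. Fill this with a hyperbolic manifold $N_V$ having it as totally geodesic boundary \cite{FMP}, and form $N_W$ likewise. These manifolds are acylindrical. It follows that $Q=N_V\cup_GN_W$ is a hyperbolic block, and that only peripheral curves of $G$ are homotopic into $\partial Q$. Put $M=H\cup Q$ and $P=R\cup G$. From now on in this section, $V$ and $W$ denote the sides of $P$. Their groups contain no $\ZZ^2$, since the cores of the annuli form a malnormal family in $\pi_1N_V$ and in $\pi_1N_W$. So Proposition~\ref{prop:closed} applies to $P$.

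We must show that capping off loses no information. Assume that $R$ is strongly irreducible, and consider reduced positions of $\T=\partial H$, carrying $Q$ along with them. Up to isotopy in $P$, call a position \textit{standard} if $P\cap Q=G$. Call it \textit{shifted} if $P\cap Q$ consists of annuli and a connected bicompressible surface $\Sigma\supset G$ with $\chi(\Sigma)=\chi(G)-2$. The group $\pi_1N_V$ does not split over a trivial or cyclic subgroup. So in either kind of position it is carried by the component $U_V$ of $V\cap Q$ containing $G$, and similarly for $W$.

\begin{lemma}\label{lem:shift}
Standard and shifted positions are not weak, and a move takes each kind to the other. In a shifted position, a simple closed curve in $\Sigma$ that is conjugate into $\pi_1N_V$ in $U_V$, and into $\pi_1N_W$ in $U_W$, can be isotoped off $\partial G$.
\end{lemma}

\begin{proof}
A standard position is not weak, since $G$ is incompressible and $R$ is strongly irreducible. A move attaches a box to $G$ and gives a shifted position.

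Consider a shifted position. Disjoint curves in $\partial U_V$ that are conjugate into a one-ended subgroup miss some complete disk system of $U_V$, by surgery along waves. Apply this to $\partial G$. Since $\chi(\partial U_V)=\chi(G)-2$, and $G$ survives all the compressions, a minimal complete system consists of a single disk $m_V$, disjoint from $G$. Thus (C) applies to $U_V$, and every simple curve conjugate into $\pi_1N_V$ can be isotoped off $m_V$. The same holds for a disk $m_W$ in $U_W$.

Put $\partial m_V$ and $\partial m_W$ in minimal position with each other and with $\partial\Sigma$. Let $Y\supset G$ be the union of the components of $\Sigma-(\partial m_V\cup\partial m_W)$ of negative Euler characteristic. Now $Y$ embeds in the boundary of $U_V$ cut along $m_V$, which has Euler characteristic $\chi(G)$. If $\chi(Y)<\chi(G)$, then $\partial Y$ contains a $V$-curve, and likewise a $W$-curve. These lie in $R$, a contradiction. So $\chi(Y)=\chi(G)$, and since $R$ has no annuli, $Y=G$. This proves the last assertion.

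Suppose that the position is weak, with $V$-curve $d$ and $W$-curve $e$. We replace $d$ by a $V$-curve missing both $e$ and $G$. There is nothing to do unless $d\subset\Sigma$ bounds a once-punctured torus $\Theta\subset\partial U_V$ containing $\partial m_V$. If $\Theta$ contains a curve of $\partial\Sigma$, then this curve and $\partial m_V$ fill $\Theta$, so $d$ already misses $G$. Otherwise $\Theta\subset\Sigma$, and we replace $d$ by $\partial m_V$ unless $e$ crosses $\partial m_V$. In that case $e$ is nonseparating, so $e=\partial m_W$. Again $\Theta$ is filled by curves missing $G$, and $d$ misses $G$. Treating $e$ in the same way gives a weak reduction of $R$, a contradiction.

The box of a move from this position therefore lies in $Q$. What remains of $\Sigma$ is incompressible, has Euler characteristic $\chi(G)$, and misses the essential disks $\delta\subset U_V$ and $\delta'\subset U_W$ of Lemma~\ref{lem:move}. By (C), its nonannular components miss $m_V$ and $m_W$, so they lie in $Y=G$. Their boundary curves are homotopic into $\partial Q$, hence peripheral in $G$. So they form a copy of $G$. Reducing removes all annuli from $Q$, and cannot join two boundary curves of $G$, since $R$ has no annuli. The result is standard.
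\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By Lemma~\ref{lem:shift} and Corollary~\ref{cor:moves}, $P$ is weakly reducible if and only if $R$ is. Suppose that they are not, and put $P'=R'\cup G$. If $P'$ is not twist equivalent to $P$, then $R'$ is not twist equivalent to $R$. Otherwise there is a homeomorphism $f$ of $M$, isotopic to a product of twists, with $f(P')=P$. It suffices to show that the required homeomorphism of $H$ exists, as it can then be found by search.

The group of $f(N_V)$ does not split over a trivial or cyclic subgroup, and is not conjugate into $\pi_1H$. So it is conjugate in $\pi_1V$ into $\pi_1N_V$, and similarly for $W$. Let $\gamma$ be a nonperipheral essential simple closed curve in $f(G)$. It is not homotopic into $H$. Apply Lemma~\ref{lem:move} with $\gamma'=\gamma$ until reaching a standard or shifted position that misses $\gamma$. Then $\gamma\subset Q$. Since $\gamma$ is not homotopic into $\T$, the conjugacies hold in $U_V$ and $U_W$. By Lemma~\ref{lem:shift}, $\gamma$ can be isotoped off $\partial G$. This holds for every $\gamma$, so $f(G)$ is isotopic into $G$, and hence to $G$.

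By acylindricity we can now isotope $f$, keeping $f(P')=P$, so that it preserves $N_V$ and $N_W$. It induces an inner automorphism of $\pi_1Q$, and so of the self-normalizing subgroup $\pi_1G$. Thus it preserves each oriented curve of $\partial G$ and acts trivially on the homology of $\partial Q$. After an adjustment near $\partial H$, its restriction to $H$ fixes $\partial H$ and takes $R'$ to $R$.
\end{proof}

\section{The algorithm}
\label{sec:algorithm}

Let $P$ be a Heegaard surface of genus at least three in a closed irreducible toroidal manifold $M$. Note that every incompressible torus meets $P$. A submanifold is \textit{full} if no $V$-curve or $W$-curve is disjoint from it.

\begin{definition}
A \textit{window} is a full submanifold $H\subset M$ with the following properties.
\begin{enumerate}
\item No curve of $P\cap\partial H$ is null-homotopic in $M$.
\item $H$ is a block whose boundary is incompressible in $M$, or a solid torus such that the annuli of $\partial H-P$ are isotopic into an incompressible torus.
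\item $P\cap H$ is bicompressible and has no annulus components, and no annulus of $P-H$ is parallel into $\partial H$.
\end{enumerate}
It is \textit{strong} if $P\cap H$ is strongly irreducible and, when $H$ is a solid torus, has Euler characteristic $-2$. An \textit{exit} of $H$ is a box $B=Z\times[0,1]\subset H$, meeting $\partial H$ in $Z\times\{0\}$, for which $P\cap(H-B)$ is incompressible.
\end{definition}

The sides of $P\cap H$ are $\pi_1$-injective in $V$ and $W$, so they are unions of handlebodies. By Proposition~\ref{prop:local}, one can decide whether a window is strong. M. Scharlemann \cite{Sc} proved that a strongly irreducible Heegaard surface which meets the boundary of a solid torus in essential nonmeridional curves meets the solid torus in annuli with at most one tube attached. So if $P$ is strongly irreducible, then every window is strong and every box is full.

Windows arise as follows. Let $\T$ be a maximal system of disjoint nonparallel incompressible tori, in a reduced position. It cuts $M$ into blocks. Suppose that all $V$-curves and $W$-curves of $P-\T$ lie in one component. Cut the block containing that component along all the annuli of $P-\T$ in it, take the piece containing the component, and shrink it slightly. We claim that the result $H$ is a window.

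Annuli in a block are boundary parallel or vertical in some fibration, so $H$ is a block or a solid torus. Every component of $M-H$ contains a torus of $\T$, and (2) follows. If an annulus of $P-H$ were parallel into $\partial H$, take an innermost one. The tori $\T$ cross it, and meet the region of parallelism in annuli. An outermost one of these shows that $\T$ is not reduced. This proves the claim.

\begin{lemma}\label{lem:exits}
The exits of a strong window can be listed, up to homeomorphisms of $(M,P)$.
\end{lemma}

\begin{proof}
Let $B$ be an exit of $H$, and let $R=P\cap H$. If $Z$ is an annulus, there are finitely many possibilities for $(B,P\cap B)$. If $Z$ is a torus, there are finitely many for each slope on $Z\times\{1\}$. The curves of that slope cannot all bound annuli parallel into $Z\times\{1\}$, since this torus cannot be isotoped off $P$. So the slope belongs to an essential surface in $H-B$ whose other slopes are known. By (A) and (B) it lies in a finite computable set.

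We can therefore list, up to twist equivalence, all unions $R'$ of a possible surface in $B$ and an incompressible surface in $H-B$, with $\partial R'=\partial R$ and $\chi(R')=\chi(R)$. Discard those which fail the hypotheses of Proposition~\ref{prop:local}, or for which $B$ lacks a $V$-curve or a $W$-curve. Apply the proposition to the others, and record the image of $B$ whenever it supplies a homeomorphism. Every exit differs from a recorded one by a homeomorphism of $(H,R)$ fixing $\partial H$.
\end{proof}

\begin{lemma}\label{lem:windows}
The windows whose interiors contain a given full box $B$ can be listed, up to homeomorphisms of $(M,P)$.
\end{lemma}

\begin{proof}
Let $N$ be the closure of $M-B$. Since $B$ is full, $F=P\cap N$ is incompressible. The boundary of a window consists of incompressible tori in $N$, each meeting $F$, in at most $3|\chi(P)|$ curves altogether. By condition (3) the intersection is minimal, and such a position is unique up to isotopy preserving $F$ \cite{Wa}. Make $F$ horizontal or vertical in each Seifert piece of the JSJ decomposition of $N$. We may then assume that each of our tori is vertical or parallel to a boundary torus of a piece.

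In a piece where $F$ is vertical or empty, the tori project to curves meeting a fixed system of arcs a bounded number of times. There are finitely many of these, up to homeomorphisms of the base that fix its boundary, its cone points and the arcs. Such homeomorphisms lift. In a piece where $F$ is horizontal, the systems of curves fall into finitely many orbits under the mapping class group of the base. By (B), a subgroup of finite index, whose cosets can be listed, lifts to homeomorphisms that fix the boundary and preserve $F$.

This gives a finite list of systems of tori, and we test which of them bound windows. The condition on annuli in (2) needs no test. Indeed, if $B$ lies in a solid torus then $Z$ is an annulus. The piece of $N$ containing $\partial B$ is Seifert fibered with the curves of $\partial F$ as fibers, and a torus of $N$ that compresses in $M$ is vertical in this piece. The annuli in question are then isotopic to $Z$.
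\end{proof}

\begin{lemma}\label{lem:finite}
There are only finitely many full boxes, up to homeomorphisms of $(M,P)$.
\end{lemma}

\begin{proof}
Let $B$ be a full box, and let $C\supset B$ be a product neighborhood of the torus containing $Z$, with $C=B$ if $Z$ is a torus. Make $\partial C$ meet $P$ minimally. Then $P-C$ is essential in $M-C$, and it meets both components of $\partial C$, in slopes $a$ and $b$. If $Z$ is an annulus, then $P\cap(C-B)$ is vertical and $a=b$ is the slope of $Z$. In either case $a$ and $b$ have bounded intersection number. The components of $M-C$ are not all flat blocks, since otherwise $\chi(P)=-2$. So the torus is a JSJ torus or is vertical, and there are finitely many choices of $C$ up to homeomorphisms of $M$. Fix one.

On a JSJ torus of $M-C$, only finitely many slopes of $P$ can occur. This is clear next to a hyperbolic or flat piece. Otherwise the slope has bounded intersection with two different fibers. The number of curves is also bounded, as $P$ cannot have annuli on both sides.

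By (A) and (B), there are now finitely many choices for $a$ and $b$, unless both sides of $C$ lie on one Seifert piece with hyperbolic base, in which $P$ is horizontal. Consider that case. If the fibers on the two sides differ, then $a$ and $b$ cannot both be long, since they would be nearly parallel to the two fibers and would intersect many times. So one of them lies in a finite set, and by (B) so does the other. If the fibers agree, there is a vertical torus or Klein bottle crossing $C$ once. Twisting along it acts on $C$ by a Dehn twist about the fiber. This moves $a$ into a finite set, and again $b$ follows.

So there are finitely many possibilities for $B$ and $P\cap B$, up to homeomorphisms of $M$. For each, the same bounds hold on the JSJ tori of $M-B$. By (A) and (B), there are finitely many possibilities for $P-B$, up to homeomorphisms fixing $B$. The triples $(M,P,B)$ therefore have finitely many homeomorphism types.
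\end{proof}

\begin{theorem}\label{thm:main}
There is an algorithm which, given a Heegaard diagram of a closed orientable $3$-manifold, decides whether the splitting is strongly irreducible.
\end{theorem}

\begin{proof}
We may assume that the Heegaard surface $P\subset M$ has genus at least two. If $P$ is weakly reducible, a search through pairs of curves will discover this. We run that search alongside a second procedure, which must halt and report success exactly when $P$ is strongly irreducible.

If $M$ is reducible or has Heegaard genus at most one, then $P$ is reducible, by the theorems of Haken, Waldhausen and Bonahon--Otal (see \cite{Sur}). For any other $M$, a splitting of genus two is strongly irreducible. So assume that $M$ is irreducible, of Heegaard genus at least two, and that $P$ has genus at least three. If $M$ is hyperbolic, use Proposition~\ref{prop:closed}.

Suppose that $M$ is Seifert fibered over the sphere with three exceptional fibers. By \cite{MoS,Se}, $P$ is irreducible exactly when it is the horizontal splitting at a fiber whose multiplicity exceeds the least common multiple of the others. A manifold of this kind with a horizontal splitting has nonzero Euler number, so it is not Haken, and its irreducible splittings are strongly irreducible \cite{CG}. We search for a homeomorphism from $P$ to such a splitting.

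In the remaining case $M$ is toroidal. Construct a maximal system $\T$ of tori, and search for a reduced position. One exists if $P$ is strongly irreducible, since $P$ can then be isotoped to meet an incompressible surface in curves essential in both \cite{Sch}. Check that the $V$-curves and $W$-curves of $P-\T$ lie in one component, and form its window. Now use Lemmas~\ref{lem:exits} and~\ref{lem:windows} alternately, listing the exits of each window found and the windows around each exit found. Check that each window is strong and that each exit is full, and abandon the procedure if any check fails. At the same time, search for homeomorphisms of $(M,P)$ between the boxes found. Report success when each box of the latest generation has been matched with a box of an earlier one.

If $P$ is strongly irreducible, no check fails. By Lemma~\ref{lem:finite}, some generation contains no new type of box, so the procedure succeeds.

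Conversely, suppose that it succeeds. We claim that every position reached from the initial one by moves has a window, equivalent under a homeomorphism of $(M,P)$ to one that was examined. Assume this for one position. The box of a move from it is an exit of its window. So the box is equivalent to one that was listed, and hence to one whose windows were listed. In particular it is full. It is disjoint from the next position, so all $V$-curves and $W$-curves of that position lie in the component through the box. The next position therefore has a window containing the box, and the claim follows by induction.

All these windows are strong, so none of these positions is weak. By Corollary~\ref{cor:moves}, $P$ is strongly irreducible.
\end{proof}

Running the algorithm on all diagrams of a given size yields a bound on the size of the simplest weak reduction.

\begin{corollary}
There is a computable function $f$ with the following property. If a Heegaard diagram of genus $g\ge2$ with $n$ crossings defines a splitting of Hempel distance at most one, then there are disjoint meridian disks of the two handlebodies whose boundaries meet the diagram in at most $f(g,n)$ points.
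\end{corollary}

\end{document}
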